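# Haldane's exponent for the Lieb–Liniger gas at every repulsive coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haldane predicted that the ground-state one-body density matrix of the one-dimensional Bose gas decays like $|x|^{-1/(2K)}$, where $K$ is the Luttinger parameter. We establish this exponent for the Lieb–Liniger gas at every finite repulsive coupling and every density. We prove a pointwise upper bound and a matching lower bound for averages on every length scale. Both are uniform in the volume and sharp up to constant factors. In particular the condensate contains of order $N^{1-1/(2K)}$ particles, which extends Lenard's $\sqrt N$ law from impenetrable bosons to all couplings.

## 1. The result

Fix $c,\rho>0$. Consider $N$ bosons on a circle of length $L=N/\rho$, with Hamiltonian $H=-\Delta+2c\sum_{i<j}\delta(x_i-x_j)$. It is defined by the closed form

$$\mathfrak h[\Phi]=\int|\nabla\Phi|^2+2c\sum_{i<j}\int\delta(x_i-x_j)|\Phi|^2$$

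on symmetric $H^1$ functions. Let $\Psi>0$ be the normalised ground state and $E_0$ its energy. With $(\psi(x)\Phi)(\cdot)=\sqrt N\,\Phi(x,\cdot)$, the one-body density matrix and the momentum distribution are

$$\gamma(x)=\langle\psi(x)\Psi,\psi(0)\Psi\rangle,\qquad \hat\gamma(k)=\int_0^L\gamma(x)e^{-ikx}dx\quad\big(k\in\tfrac{2\pi}L\mathbb Z\big).$$

The condensate number is $N_0=\hat\gamma(0)$.

Put $\theta(\lambda)=2\arctan(\lambda/c)$, $\beta=\theta'/2\pi$ and $(Tu)(\lambda)=\int_{-q}^q\beta(\lambda-\nu)u(\nu)\,d\nu$. The dressed charge $Z$ and the Fermi rapidity $q$ are determined by $Z=1+TZ$ and $\int_{-q}^qZ=2\pi\rho$. Set

$$K=Z(q)^2>1,\qquad \eta=\frac1{2K}.$$

**Theorem.** For all $c,\rho>0$ there are $\kappa,C>0$ such that the following hold for all large $N$.

1. For $|x|\le L/2$,
$$\gamma(x)\le C(1+|x|)^{-\eta}.$$
2. For $1\le r\le L/2$, both
$$\frac1r\int_0^r\gamma(x)\,dx\qquad\text{and}\qquad\frac1L\sum_{|k|\le1/r}\hat\gamma(k)$$
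lie between $\kappa r^{-\eta}$ and $Cr^{-\eta}$. Moreover, $\gamma(x)\ge\kappa r^{-\eta}$ on a subset of $[\kappa r,r]$ of measure at least $\kappa r$.
3. $\kappa N^{1-\eta}\le N_0\le CN^{1-\eta}$.

The constants do not depend on $L$, so the bounds on $\gamma$ pass to the thermodynamic limit. We do not determine the amplitude of the power law, and we do not prove the lower bound at every individual $x$.

### Previous results

The exponent was predicted by Haldane [H]. At $c=\infty$, where $K=1$, the problem reduces to Toeplitz and Fredholm determinants. There Lenard [Le] proved $N_0=O(\sqrt N)$, and precise asymptotics are due to Widom [W], Vaidya and Tracy [VT], and Claeys and Krasovsky [CK].

For $c<\infty$, the strongest results I know of are the following.

* Pitaevskii and Stringari [PS] exclude condensation assuming a bound on the static density response. This gives no exponent.
* Kozlowski [K2] derives the full asymptotic expansion of $\gamma$, conditionally on conjectures about the convergence of certain series. The form factor summations of [KKMST, SGCI] also rely on unproved assumptions.
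* Kozlowski [K1] proves a determinant formula for the matrix elements of $\psi(0)$ and finds their large-$L$ behaviour for a fixed number of particle–hole pairs. This yields the lower bound in part 3 once a certain Fredholm determinant is known to be nonzero.

What is new here is the sharp upper bound, in all three parts, and the lower bound at scales $r\ll L$. Both are unconditional and hold at all couplings.

### Method

Bolte and Kerner [BK] treat contact interactions through closed forms on a dissected configuration space and obtain spectral information by comparing forms. We use a similar dissection and comparison to control particle numbers in arbitrary states (Section 3). Separately, we compare $\mathfrak h$ with a function of the total momentum, which gives Landau's criterion with the exact sound velocity (Section 2).

The contact term does not involve derivatives, so it drops out when this comparison is tested on $e^{\sum g(x_i)}\Psi$. For analytic $g$ we obtain a sharp Gaussian bound on density fluctuations. A complex gauge transformation in the manner of McBryan–Spencer [MS] and Koma–Tasaki [KT] then gives part 1 (Section 4). For the lower bound we estimate form factors with unboundedly many particle–hole pairs and sum them (Sections 5 and 6).

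Throughout, $\kappa$, $C$ and the constants in $O(\cdot)$ and $\asymp$ depend only on $c$ and $\rho$, and $N$ is large. On the circle, $|x|$ denotes the distance to $0$.

## 2. Landau's criterion with the exact velocity

We use two standard facts. A third, (B3), is stated in Section 5.

**(B1)** [LL, YY, D] The $n$-particle space has an orthonormal basis of joint eigenvectors of $H$ and $P=-i\sum_j\partial_j$, indexed by sets $I_1<\dots<I_n$ in $\mathbb Z+\frac{n+1}2$. The eigenvalues are $\sum\lambda_j^2$ and $\sum\lambda_j=\frac{2\pi}L\sum I_j$, where $\lambda_1<\dots<\lambda_n$ is the unique real solution of

$$\xi(\lambda_j)=I_j,\qquad \xi(\lambda):=\frac1{2\pi}\Big(L\lambda+\sum_l\theta(\lambda-\lambda_l)\Big).\tag{2.1}$$

The ground state has $I_j=j-\frac{n+1}2$.

**(B2)** [LL, Li, KBI] The function $e(\rho)=\frac1{2\pi}\int_{-q}^q\lambda^2Z(\lambda)\,d\lambda$ is smooth on $(0,\infty)$, with $e(0+)=0$ and $e''>0$.

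The operator $T$ has norm less than $1$ on bounded functions and preserves positivity. If $u$ is odd and nonnegative on $[0,q]$, then $Tu$ is odd and nonnegative on $[0,\infty)$. Also

$$(Tu)'=Tu'-u(q)\beta(\cdot-q)+u(-q)\beta(\cdot+q).\tag{2.2}$$

Let $p(\lambda)=\int_0^\lambda Z$, so that $p(q)=\pi\rho$. Define $\varepsilon=\lambda^2-h+T\varepsilon$, with $h$ chosen so that $\varepsilon(\pm q)=0$. Then $\varepsilon'=2\lambda+T\varepsilon'$, so $\varepsilon'\ge2\lambda$ for $\lambda\geq0$. The sound velocity is $v=\varepsilon'(q)/Z(q)$.

By (2.2), $(1-T)Z'=-Z(q)[\beta(\cdot-q)-\beta(\cdot+q)]$. Integrating against $\varepsilon'$ over $[-q,q]$ gives $4qZ(q)-4\pi\rho=-2Z(q)(\varepsilon'(q)-2q)$. This is the familiar relation

$$v=2\pi\rho/K=4\pi\rho\eta.\tag{2.3}$$

Write $\mu_1<\dots<\mu_N$ and $\xi_0$ for the roots and the counting function (2.1) of $\Psi$.

**Lemma 1.** Uniformly on $\mathbb R$, $\xi_0=Lp/2\pi+O(1)$ and $\xi_0'=LZ/2\pi+O(1)$. Hence $\mu_N=-\mu_1=q+O(1/L)$.

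*Proof.* Let $[u]$ be the truncation of $u$ to $[-N/2,N/2]$. Put $\xi_*=Lp/2\pi$ and $s(\nu)=\frac12\sum_j\operatorname{sgn}(\nu-\mu_j)$. Then

$$\xi_0-\xi_*=\beta*(s-[\xi_*]),\qquad |s-[\xi_0]|\le\tfrac12.$$

Since $q\le\pi\rho$ and $|\mu_j|\le\pi\rho$, the function $s-[\xi_*]$ is supported in $[-\pi\rho,\pi\rho]$. So $d=\|\xi_0-\xi_*\|_\infty$ satisfies $d\le(d+\frac12)\int_{-\pi\rho}^{\pi\rho}\beta$, and hence $d\le C$. Differentiating the convolution gives the second claim. ∎

Let $\mathfrak a[\Phi]=\mathfrak h[\Phi]-E_0\|\Phi\|^2$.

**Proposition 2.** We have $E_0=Le(\rho)+O(1/L)$. For all $\Phi$ in the form domain,

$$v\langle\Phi,P\Phi\rangle\le\mathfrak a[\Phi]+C\|P\Phi\|^2+CL^{-1}\|\Phi\|^2.\tag{2.4}$$

*Proof.* Take any $N$-particle Bethe state, with quantum numbers $\mathcal I$, energy $E$ and momentum $P$. Uniformly in the state, $\xi'\asymp L$ and $|\xi''|\le CL$.

Let $\mathcal S=\{I_-,\dots,I_+\}$ be the set of points of $\mathbb Z+\frac{N+1}2$ in $[\xi(-q),\xi(q)]$. Write $\sum_{\mathcal A}\varphi$ for $\sum_{I\in\mathcal A}\varphi(\xi^{-1}(I))$. For fixed smooth $\varphi$, the midpoint rule gives

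$$\sum_{\mathcal S}\varphi=\int_{-q}^q\varphi\,d\xi+\varphi(q)\big(I_++\tfrac12-\xi(q)\big)+\varphi(-q)\big(\xi(-q)-I_-+\tfrac12\big)+O(1/L).$$

Now sum the equation for $\varepsilon$, and the identity $p(\lambda)=\lambda+\frac1{2\pi}\int_{-q}^q\theta(\lambda-\nu)Z(\nu)\,d\nu$, over the roots. Using $\frac1{2\pi}\int_{-q}^q\varepsilon=e-h\rho$, we obtain the exact identities

$$\sum_{\mathcal I}\varepsilon=E-Le+\int_{-q}^q\varepsilon\,d\xi,\qquad \sum_{\mathcal I}p=P-\pi\rho\big(\xi(q)+\xi(-q)\big)+\int_{-q}^qp\,d\xi.$$

The function $\varepsilon$ is nonpositive exactly on $[-q,q]$. Subtracting the midpoint formula therefore gives

$$E-Le=\sum_{\mathcal I\triangle\mathcal S}|\varepsilon|+O(1/L),\qquad P=\sum_{\mathcal I}p-\sum_{\mathcal S}p+\pi\rho(I_++I_-)+O(1/L).\tag{2.5}$$

For the ground state, Lemma 1 shows that $\mathcal I\triangle\mathcal S$ has $O(1)$ elements, with rapidities within $O(1/L)$ of $\pm q$. This proves the first claim.

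Put $d=\big||p|-\pi\rho\big|$. Since $I_++I_-\in\mathbb Z$, (2.5) gives

$$\operatorname{dist}(P,\pi\rho\mathbb Z)\le\sum_{\mathcal I\triangle\mathcal S}d+C/L.$$

Near $\pm q$ we have $|\varepsilon|=vd+O(d^2)$, and elsewhere $|\varepsilon|\ge\kappa$. Hence $|\varepsilon|\ge\omega(d):=vd/(1+C_0d)$ for a large constant $C_0$. The function $\omega$ is increasing and subadditive. So for $|P|\le\pi\rho/2$,

$$E-E_0\ge\omega(|P|)-C/L\ge v|P|-CP^2-C/L.$$

For $|P|>\pi\rho/2$ the last expression is negative if $C$ is large. Completeness of the Bethe states gives (2.4). ∎

## 3. Dissection and number fluctuations

Let $n_I$ be the number of particles in an arc $I$.

**Lemma 3.** For every arc $I$ of length $\ell\le L/2$ and every $\Phi$ in the form domain,

$$\|(n_I-\rho\ell)\Phi\|^2\le C(1+\ell)\big(\mathfrak a[\Phi]+\|\Phi\|^2\big).$$

*Proof. Convexity.* We first claim that

$$e(s)\ge e(\rho)+e'(\rho)(s-\rho)+\kappa(s-\rho)^2\qquad(s\ge0).\tag{3.1}$$

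By (B2) it suffices to show $e(s)\ge\kappa s^2$ for large $s$. Cut a long circle with density $s$ into Neumann cells of length $2/s$. By scaling, two particles in a cell have energy at least $\kappa s$. Dropping interactions, $n$ particles in a cell have energy at least $\kappa s(n-1)/2$. Sum over the cells and apply Proposition 2 at density $s$.

*One interval.* Let $u$ be a symmetric $H^1$ function on $[0,\ell]^n$ with $\ell\ge2$, and let $\mathfrak h_\ell$ be the form on this cube with no boundary condition. Then

$$\mathfrak h_\ell[u]\ge(\ell+2)\,e\Big(\frac n{\ell+2}\Big)\|u\|^2-C\langle u,n_\partial u\rangle,\tag{3.2}$$

where $n_\partial$ counts the particles within distance $1$ of the endpoints.

To prove this we use reflection, as in [R]. Let $\varpi:[-1,\ell+1]\to[0,\ell]$ be the folding map. Choose a Lipschitz function $\chi$, vanishing at $-1$ and $\ell+1$, with $|\chi'|\le1$ and $\sum_{x\in\varpi^{-1}(y)}\chi(x)^2=1$ for a.e. $y$. Put

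$$\tilde u(x)=u(\varpi x_1,\dots,\varpi x_n)\prod_i\chi(x_i).$$

Then $\|\tilde u\|=\|u\|$. The cross terms in the kinetic energy cancel, so that energy increases by at most $C\langle u,n_\partial u\rangle$. The contact energy does not increase, because $\sum_{\varpi^{-1}(y)}\chi^4\le1$.

Since $\tilde u$ vanishes on the boundary, we may place $m$ copies of it on a circle of length $m(\ell+2)$ and symmetrise. Letting $m\to\infty$ in Proposition 2 gives (3.2).

*Dissection.* Let $\|\Phi\|=1$ and $\ell\ge2$. Dissect the configuration space according to which particles lie in $I$. On each piece apply (3.2) to $I$ and to its complement. By (3.1) and Proposition 2,

$$\frac{\|(n_I-\rho(\ell+2))\Phi\|^2}{\ell+2}\le C(\mathfrak a[\Phi]+1+n_*),\qquad n_*:=\sup_{|J|=2}\langle\Phi,n_J\Phi\rangle.$$

Taking $\ell=2$ gives $n_*^2\le C(\mathfrak a[\Phi]+1+n_*)$, so $n_*\le C(\mathfrak a[\Phi]+1)$. The lemma follows for $\ell\ge2$. A shorter arc is contained in an arc of length $2$. ∎

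Write $S(\varphi)=\sum_i\varphi(x_i)$ and $X(\varphi)=S(\varphi)-\rho\int\varphi$. Integration by parts expresses $X(\varphi)$ as an integral of $\varphi'(x)$ against $\pm(n_I-\rho|I|)$, where $I$ is the shorter arc between $x$ and any fixed point $y$. By Minkowski's inequality,

$$\|X(\varphi)\Phi\|\le C\big(\mathfrak a[\Phi]+\|\Phi\|^2\big)^{1/2}\int|\varphi'(x)|(1+|x-y|)^{1/2}dx.\tag{3.3}$$

## 4. The upper bound

Let $\mathbb E$ denote expectation with density $\Psi^2$. For real $f$, let $\mathbb E_f$ denote expectation with density proportional to $e^{2S(f)}\Psi^2$. Put $D=\sum_i\partial_i$.

Let $W$ be a symmetric, complex-valued Lipschitz function. Testing the eigenvalue equation for $\Psi$ against $|W|^2\Psi$ gives $\mathfrak a[W\Psi]=\mathbb E|\nabla W|^2$. Since $D\Psi=0$, inequality (2.4) becomes

$$v\,\mathbb E\operatorname{Im}(\overline W\,DW)\le\mathbb E|\nabla W|^2+C\,\mathbb E|DW|^2+CL^{-1}\mathbb E|W|^2.\tag{4.1}$$

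For $1\le t\le L$, call a real function $u$ on the circle *$t$-smooth* if $u=u_1+u_2$, where for some points $y_1,y_2$

$$|u_i^{(j)}(x)|\le C(t+|x-y_i|)^{-j}\qquad(j=1,2,3).$$

**Lemma 4.** If $f$ and $u$ are $t$-smooth, then

$$\mathbb E_fS(u'^2)\le\rho\int u'^2+Ct^{-3/2}\le C/t,\qquad \mathbb E_f|S(u')|\le C/t,\qquad \mathbb E_fS(u')^2\le Ct^{-4/3}.$$

*Proof.* Insert $u=u_1+u_2$ and apply (3.3) term by term. This gives

$$\|X(\varphi)\Phi\|^2\le Ct^{-j}\big(\mathfrak a[\Phi]+\|\Phi\|^2\big),\tag{4.2}$$

with $j=1,3,3,7$ for $\varphi=u',\ u'',\ u'^2,\ u''^2$ respectively.

Let $\Phi$ be the normalisation of $e^{S(f)}\Psi$, so that $\mathfrak a[\Phi]=\mathbb E_fS(f'^2)$. Taking $u=f$ in (4.2) gives $\mathfrak a[\Phi]\le C/t+Ct^{-3/2}(1+\mathfrak a[\Phi])^{1/2}$. Hence $\mathfrak a[\Phi]\le C/t$, and the first claim follows.

Put $V=S(u')=X(u')$. From (4.2) we also get

$$\mathbb E_f\big[V^2+S(f')^2\big]\le\frac Ct,\qquad \mathbb E_f\big[|\nabla V|^2+(DV)^2\big]\le\frac C{t^3},\qquad \mathbb E_fS(f'^2)^2\le\frac C{t^2}.\tag{4.3}$$

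Fix Lipschitz functions $\chi_\pm$ with $\chi_+^2+\chi_-^2=1$ and $\chi_\pm(s)=1$ for $\pm s\ge1$. Add the inequalities (4.1) for

$$W_\pm=\chi_\pm(tV)\,e^{S(f)\pm iS(u)}$$

and divide by $\mathbb Ee^{2S(f)}$. The left side is at least $v(\mathbb E_f|V|-2/t)$. The right side is at most $C/t$, by (4.3) and the first claim. This proves the second claim.

Finally, apply (4.2) with $\varphi=u'$ to the vector $V\Phi$. By (4.3) and the Cauchy–Schwarz inequality,

$$\mathbb E_fV^4\le\frac Ct\,\mathbb E_f\big[V^2+|\nabla V|^2+V^2S(f'^2)\big]\le\frac C{t^2}\Big(1+(\mathbb E_fV^4)^{1/2}\Big).$$

Thus $\mathbb E_fV^4\le Ct^{-2}$. Hölder's inequality gives $\mathbb E_fV^2\le(\mathbb E_f|V|)^{2/3}(\mathbb E_fV^4)^{1/3}\le Ct^{-4/3}$. ∎

**Proof of part 1.** Fix a point $z$ on the circle. Define

$$\mathcal L_t(x)=-\log\big(1-e^{2\pi(ix-t)/L}\big),\qquad g_t=f_t+iu_t=\eta\big(\mathcal L_t-\mathcal L_t(\cdot-z)\big),$$

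with $f_t,u_t$ real. For $1\le t\le L$, the functions $f_t$ and $u_t$ are $t$-smooth and have mean zero. They satisfy the Cauchy–Riemann equation $\partial_tf_t=-u_t'$. Also

$$\operatorname{Re}\mathcal L_t(x)=\log\frac L{t+|x|}+O(1).$$

Let $F_\pm(t)=\log\mathbb Ee^{\pm2S(f_t)}$. Apply (4.1) with $W=e^{\pm S(g_t)}$, and then Lemma 4:

$$-F_\pm'(t)=2\,\mathbb E_{\pm f_t}S(\pm u_t')\le\frac{2\rho}v\int|g_t'|^2+Ct^{-4/3}+\frac CL.\tag{4.4}$$

At $t=L$ we can write $f_L=Lu'$ with $u$ an $L$-smooth function. Lemma 4 then gives $|\frac d{ds}\log\mathbb Ee^{2sS(f_L)}|\le C$ for $|s|\le1$. Hence $F_\pm(L)\le C$.

By Parseval's identity,

$$\int_1^\infty\!\!\int|g_t'|^2\,dx\,dt=2\pi\eta^2\operatorname{Re}\big(\mathcal L_2(0)-\mathcal L_2(z)\big)=2\pi\eta^2\log(1+|z|)+O(1).$$

By (2.3), $2\rho/v=1/(2\pi\eta)$. Integrating (4.4) over $[1,L]$ therefore gives, with $f=f_1$,

$$\mathbb Ee^{\pm2S(f)}\le C(1+|z|)^\eta.\tag{4.5}$$

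For every $y$, translation invariance gives

$$\gamma(z)=e^{f(y+z)-f(y)}\big\langle\psi(y+z)e^{-S(f)}\Psi,\ \psi(y)e^{S(f)}\Psi\big\rangle.$$

For $y\in[0,1]$ the prefactor is at most $C(1+|z|)^{-2\eta}$. Integrate over these $y$, and use the Cauchy–Schwarz inequality and (4.5):

$$\gamma(z)\le C(1+|z|)^{-\eta}\big(\mathbb E_{-f}\,n_{[z,z+1]}\big)^{1/2}\big(\mathbb E_f\,n_{[0,1]}\big)^{1/2}.$$

The last two factors are bounded by Lemma 3, since $\mathbb E_{\pm f}S(f'^2)\le C$. ∎

## 5. A uniform lower bound on form factors

For a normalised Bethe state $\Theta$ with $M=N-1$ particles, put $w=|\langle\Theta,\psi(0)\Psi\rangle|^2$. By completeness,

$$\frac{\hat\gamma(k)}L=\sum_{\Theta\text{ of momentum }k}w.\tag{5.1}$$

Let $\lambda_k$ and $\xi$ be the roots and the counting function of $\Theta$. Write $\Delta(x)=\prod_{i<j}|x_i-x_j|$, and set

$$\mathcal C(\mu;\lambda)=\frac{\Delta(\mu)\Delta(\lambda)}{\prod_{j,k}|\mu_j-\lambda_k|},\qquad R(z)=\frac{\prod_j(z-\mu_j)}{\prod_k(z-\lambda_k)},\qquad Q(z)=\frac{R(z+ic)-R(z-ic)}i.$$

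Define the matrices

$$U_{kl}=\frac{\operatorname{Res}_{\lambda_k}R}{Q(\lambda_k)}\,\theta'(\lambda_k-\lambda_l),\qquad (G_\lambda)_{kl}=2\pi\xi'(\lambda_k)\delta_{kl}-\theta'(\lambda_k-\lambda_l),$$

and define $G_\mu$ in the same way from $\xi_0$.

**(B3)** Whenever the denominators are nonzero,

$$w=\mathcal C(\mu;\lambda)^2\;\frac{c\prod_{j,k}|\mu_j-\lambda_k+ic|^2}{\prod_{j,j'}|\mu_j-\mu_{j'}+ic|\,\prod_{k,k'}|\lambda_k-\lambda_{k'}+ic|}\;\prod_k\Big|\frac{Q(\lambda_k)}{R(\lambda_k+ic)}\Big|^2\;\frac{|\det(1+U)|^2}{\det G_\mu\det G_\lambda}.$$

This is [K1, Theorem 2.2], divided by the Gaudin–Korepin norms [Ko]. An earlier version is in [KKS].

We consider states indexed by pairs of partitions $(Y,Y')$. Their quantum numbers are $n_k-N/2$, where

$$n_k=k+Y_{N-k}-Y'_k\qquad(1\le k\le M).$$

The momentum of such a state is $2\pi(|Y|-|Y'|)/L$. We assume

$$\delta:=(|Y|+|Y'|+1)/L\le\delta_0,$$

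where $\delta_0\le\rho/8$ is a small constant. All roots then lie in a fixed compact interval $B\supset[-q,q]$.

### 5.1 The shift function

Any two solutions $\lambda,\tilde\lambda$ of (2.1), with arbitrary real right sides $I,\tilde I$, satisfy

$$\sum_k|\lambda_k-\tilde\lambda_k|\le\frac{2\pi}L\sum_k|I_k-\tilde I_k|.\tag{5.2}$$

To see this, subtract the equations, multiply by $\operatorname{sgn}(\lambda_k-\tilde\lambda_k)$ and sum. The $\theta$ terms contribute a nonnegative amount, because $\theta$ is odd and increasing.

The numbers $\mu_2,\dots,\mu_N$ solve the $M$-particle equations with right sides $k-N/2+O(1)$. Hence $\sum_k|\mu_{k+1}-\lambda_k|\le C$. The signed measure $\sigma=\sum_j\delta_{\mu_j}-\sum_k\delta_{\lambda_k}$ has total mass $1$, and it therefore satisfies

$$\Big|\int\varphi\,d\sigma\Big|\le C\|\varphi\|_{C^1(B)},\qquad\Big|\iint\varphi\,d\sigma\,d\sigma\Big|\le C\|\varphi\|_{C^2(B^2)}.\tag{5.3}$$

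Define

$$\alpha(\lambda)=\tfrac12+\xi(\lambda)-\xi_0(\lambda)=\tfrac12-\frac1{2\pi}\int\theta(\lambda-\nu)\,d\sigma(\nu),\qquad a=\alpha(\mu_N),\qquad b=1-\alpha(\mu_1).$$

By (5.3), the functions $\alpha,\alpha',\alpha''$ are uniformly bounded. Put $a_*=1/(2Z(q))\in(0,\frac12)$, so that $2a_*^2=\eta$.

**Lemma 5.** If $\delta_0$ is small, then $\kappa\le\alpha\le1-\kappa$ on $B$. There is a fixed invertible $2\times2$ matrix $A$ such that

$$(a,b)=(a_*,a_*)+L^{-1}A(|Y|,|Y'|)+O(\delta^2+1/L).\tag{5.4}$$

Adding one box to $Y$ or $Y'$ changes $(a,b)$ by $O(1/L)$.

*Proof.* The last claim follows from (5.2).

Let $\hat\lambda_k=\xi^{-1}(k-N/2)$. Then $\xi(\mu_{k+1})-\xi(\hat\lambda_k)=\alpha(\mu_{k+1})$. Since $\xi'=\xi_0'+O(1)$, Lemma 1 gives

$$\mu_{k+1}-\hat\lambda_k=\alpha(\mu_{k+1})(\mu_{k+1}-\mu_k)+O(L^{-2}),\qquad \lambda_k-\hat\lambda_k=\frac{2\pi(n_k-k)}{LZ(q)}\big(1+O(\delta)\big).$$

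For the second formula, note that both points lie within $O(\delta)$ of $\pm q$ when $\pm(n_k-k)>0$.

In the definition of $\alpha$, split each difference between $\mu_{k+1}$ and $\lambda_k$ at $\hat\lambda_k$. The first parts form a Riemann sum for $T\alpha$. With $\tau(\lambda)=\frac12-\frac1{2\pi}\theta(\lambda+q)>0$, we obtain

$$\alpha=\tau+T\alpha-\frac{2\pi}{LZ(q)}\big(|Y|\,\beta(\cdot-q)-|Y'|\,\beta(\cdot+q)\big)+O(\delta^2+1/L).$$

Put $\alpha_*=(1-T)^{-1}\tau>0$ and $\varrho=(1-T)^{-1}\beta(\cdot-q)>0$. Then, uniformly on $\mathbb R$,

$$\alpha(\lambda)=\alpha_*(\lambda)-\frac{2\pi}{LZ(q)}\big(|Y|\varrho(\lambda)-|Y'|\varrho(-\lambda)\big)+O(\delta^2+1/L).$$

Since $\tau(\lambda)+\tau(-\lambda)=1-(T1)(\lambda)$, we have $\alpha_*(\lambda)+\alpha_*(-\lambda)=1$. So $0<\alpha_*<1$, which gives the first claim.

By (2.2), $(1-T)\alpha_*'=-\alpha_*(q)[\beta(\cdot-q)+\beta(\cdot+q)]$. Integrating against $Z$ gives $2\alpha_*(q)-1=-2\alpha_*(q)(Z(q)-1)$. Thus $\alpha_*(q)=a_*$, a form of an identity of Korepin and Slavnov [KS]. This proves (5.4) with

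$$A=-\frac{2\pi}{Z(q)}\begin{pmatrix}\varrho(q)&-\varrho(-q)\\-\varrho(-q)&\varrho(q)\end{pmatrix}.$$

Positivity of $T$ on odd functions gives $\varrho(q)>\varrho(-q)>0$, so $A$ is invertible. ∎

### 5.2 The determinant

**Lemma 6.** If $\delta_0$ is small, then $|\det(1+U)|\ge\kappa$.

*Proof.* Put $\alpha_j=\alpha(\mu_j)\in(0,1)$ and

$$y_j:=\xi(\mu_j)+N/2=j-1+\alpha_j.\tag{5.5}$$

First let $Y=Y'=\emptyset$. Then $\xi(\lambda_k)+N/2=k$, so the $\lambda_k$ interlace the $\mu_j$. Hence $R(z)=z+\text{const}-\sum_ku_k/(z-\lambda_k)$ with all $u_k>0$, and

$$Q(x)=2c+\sum_ku_k\,\theta'(x-\lambda_k).$$

Since $\log|R(z)|=\int\log|z-\nu|\,d\sigma(\nu)$, the bound (5.3) shows that $|Q|\le C$ within distance $c/2$ of $B$. In particular $\sum u_k\le C$.

The matrix $-U$ is similar to a positive semidefinite matrix, because $\theta'$ is a positive definite function. It is also similar to the nonnegative matrix with entries $\theta'(\lambda_k-\lambda_l)u_l/Q(\lambda_k)$. The row sums of the latter are $1-2c/Q(\lambda_k)\le1-\kappa$, and its trace is at most $C$. So the eigenvalues of $-U$ lie in $[0,1-\kappa]$ and have bounded sum. This proves the claim in this case.

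For general $(Y,Y')$, write $R_\emptyset$ and $Q_\emptyset$ for the functions just considered. By Cauchy's estimates, there is a fixed $d\in(0,c/4)$ such that $|Q_\emptyset|\ge c$ on the $d$-neighbourhood of $B$. Let $\Gamma$ be the boundary of that neighbourhood.

By (5.2), $R/R_\emptyset=1+O(\delta)$ at distance at least $d$ from $B$. So for small $\delta_0$ we have $|Q|\ge c/2$ on and inside $\Gamma$. Expansion in principal minors and the residue theorem give

$$\det(1+U)=\sum_{m\ge0}\frac1{m!}\oint_{\Gamma^m}\det\Big[\frac{R(z_i)\,\theta'(z_i-z_j)}{2\pi i\,Q(z_i)}\Big]_{i,j\le m}dz_1\cdots dz_m.$$

The kernel is uniformly bounded on $\Gamma^2$ and differs by $O(\delta)$ from the kernel for empty partitions. By Hadamard's inequality, the two series differ by $O(\delta)$. ∎

### 5.3 The Cauchy product

For a box of a partition, let $g$ be its content (column minus row) and $\mathrm{hk}$ its hook length. Define

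$$\mathsf m_a(Y)=\prod_{\square\in Y}\Big(\frac{g-a}{\mathrm{hk}}\Big)^2,\qquad \Xi(Y)=\frac1N\sum_{\square\in Y}\log\frac N{1+|g|},\qquad \mathcal V_a(Y)=L^{-a^2}\,\mathsf m_a(Y)\,e^{-C_1\Xi(Y)}.$$

**Proposition 7.** For a suitable constant $C_1$, we have $w(Y,Y')\ge\kappa\,\mathcal V_a(Y)\,\mathcal V_b(Y')$.

*Proof. Step 1: passing to the variables (5.5).* In (B3), the second factor equals $c\exp(-\iint\log|x-x'+ic|\,d\sigma\,d\sigma)$. It is of order $1$ by (5.3). Since $\arg R(\lambda+ic)=\pi\alpha(\lambda)$, the third factor is

$$\prod_k4\sin^2\pi\alpha(\lambda_k)\asymp\prod_k4\sin^2\pi\alpha_{k+1}.$$

The matrices $G_\mu$ and $G_\lambda$ are positive definite by diagonal dominance. Hadamard's inequality and $\xi_0'/\xi'=1+O(1/L)$ give

$$\det G_\mu\det G_\lambda\le C\prod_j2\pi\xi'(\mu_j)\prod_k2\pi\xi'(\lambda_k).$$

Moreover, by (5.3) and because $\sigma$ has mass $1$,

$$\frac{\mathcal C(y;n)^2}{\mathcal C(\mu;\lambda)^2}\prod_j\xi'(\mu_j)\prod_k\xi'(\lambda_k)=\exp\iint\log\frac{\xi(x)-\xi(x')}{x-x'}\,d\sigma\,d\sigma\asymp L.$$

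Together with Lemma 6, these estimates give

$$w\ge\frac\kappa L\,\mathcal C(y;n)^2\prod_{k=1}^M\Big(\frac{\sin\pi\alpha_{k+1}}\pi\Big)^2.\tag{5.6}$$

The sequence $\alpha_j$ lies in $[\kappa,1-\kappa]$. Its first differences are $O(1/N)$ and its second differences are $O(1/N^2)$.

*Step 2: the configuration $n^0=(1,\dots,M)$, with the same $y$.* The factors of $\mathcal C(y;n^0)$ that involve $y_1$ give

$$\prod_k\Big(1+\frac{\alpha_{k+1}}{k-1+b}\Big)\asymp N^{1-b}.$$

The remaining factors give $\prod_k\alpha_{k+1}^{-1}\cdot\exp\sum_{k<l}\phi_{l-k}(\alpha_{k+1},\alpha_{l+1})$, where

$$\phi_d(s,s')=\log\frac{d(d+s'-s)}{(d+s')(d-s)}=\frac{ss'}{d^2}+O(d^{-3})\quad\text{in }C^1([\kappa,1-\kappa]^2).$$

Replacing $\phi_d(s,s')$ by $\frac12(\phi_d(s,s)+\phi_d(s',s'))$ costs $O(|s-s'|d^{-3}+|s-s'|^2d^{-2})$. These errors sum to $O(1)$ over all pairs $k<l$.

Euler's product formula reads $\log\frac{\sin\pi s}{\pi s}=-\sum_{d\ge1}\phi_d(s,s)$. So the remaining factors, multiplied by $\prod_k\pi^{-1}\sin\pi\alpha_{k+1}$, have logarithm

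$$-\frac12\sum_k\Big(\sum_{d\ge k}+\sum_{d\ge N-k}\Big)\phi_d(\alpha_{k+1},\alpha_{k+1})+O(1)=-\frac{(1-b)^2+a^2}2\log N+O(1).$$

Thus the right side of (5.6), with $n^0$ in place of $n$, is of order $L^{-a^2-b^2}$.

*Step 3: adding the boxes.* With $\Omega(x)=\prod_j(x-y_j)$,

$$\frac{\mathcal C(y;n)}{\mathcal C(y;n^0)}=\frac{\Delta(n)}{\Delta(n^0)}\prod_k\Big|\frac{\Omega(k)}{\Omega(n_k)}\Big|.$$

If only one partition is nonempty, then $\Delta(n)/\Delta(n^0)=\prod_\square(M+g)/\mathrm{hk}$, by the Weyl dimension and hook-content formulas [Ma, I.3]. In general the ratio is the product of the two such expressions, times cross factors

$$1-\frac{Y_iY'_l}{(d+Y_i)(d+Y'_l)},\qquad d=N-i-l\ge N/2.$$

The product of the cross factors is at least $1-4|Y||Y'|/N^2\ge\frac12$.

A box of $Y$ with content $g$ moves one quantum number from $x=M+g$ to $x+1$. With $\epsilon_j=\alpha_j-\alpha_{j+1}$,

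$$\Big|\frac{\Omega(x)}{\Omega(x+1)}\Big|=\frac{|g-a|}{M+g+b}\prod_{j=1}^M\Big|1-\frac{\epsilon_j}{x+1-j-\alpha_{j+1}}\Big|.$$

The logarithm of the last product is $-\sum_j\epsilon_j/(x-j+\frac12)+O(1/N)$.

If $g<0$, pair each $j>x$ with $2x+1-j$. By the bound on second differences, each pair contributes $O(N^{-2})$. For either sign of $g$, the unpaired terms have $x-j\ge|g|$. Hence the logarithm is $O\big(\frac1N\log\frac N{1+|g|}\big)$.

The reflection $x\mapsto N-x$ gives the same estimate for the boxes of $Y'$, with $a$ and $b$ interchanged. Multiplying over all boxes and squaring proves the proposition. ∎

## 6. Summing the form factors

The weights $\mathsf m_a$ are those of the $z$-measures on partitions. Their role in form factor sums was observed in [KKMST].

In Frobenius coordinates, $Y=(s_1,\dots,s_d\,|\,t_1,\dots,t_d)$ is a union of hooks $(s_i|t_i)$, and $\Xi$ is additive over these hooks. The standard formula for hook products in these coordinates [Ma] gives

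$$\mathsf m_a(Y)=\prod_i\mathsf m_a(s_i|t_i)\prod_{i<j}\Big(\frac{(s_i-s_j)(t_i-t_j)}{(s_i+t_j+1)(s_j+t_i+1)}\Big)^2.\tag{6.1}$$

For a single hook, with $(x)_s$ the rising factorial,

$$\mathsf m_a(s|t)=\Big(\frac{a\,(1-a)_s(1+a)_t}{s!\,t!\,(s+t+1)}\Big)^2\asymp\frac{(s+1)^{-2a}(t+1)^{2a}}{(s+t+1)^2}.\tag{6.2}$$

Here and below $a$ ranges over a fixed compact neighbourhood of $a_*$ in $(0,\frac12)$.

**Lemma 8.** For $1\le m\le N/8$, we have $\sum_{|Y|\le m}\mathcal V_a(Y)\ge\kappa(m/L)^{a^2}$.

*Proof.* The Cauchy identity for Schur functions [Ma, I.4], with all power sums equal to $-a$, gives $\sum_Y\mathsf m_a(Y)z^{|Y|}=(1-z)^{-a^2}$. Hence $\sum_{|Y|\le m}\mathsf m_a(Y)\asymp m^{a^2}$.

Normalise $\mathsf m_a$ to a probability measure on $\{|Y|\le m\}$. Every cross factor in (6.1) is at most $1$, and the set $\{|Y|\le m\}$ is closed under deleting a hook. So the probability that $(s|t)$ is one of the hooks of $Y$ is at most $\mathsf m_a(s|t)$.

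By (6.2) and $2a<1$, the expected number of hooks of size $j$ is therefore at most $C/j$. Such a hook contributes at most $C\frac jN\log\frac{eN}j\le C\sqrt{j/N}$ to $\Xi$. Thus $\Xi$ has bounded expectation, and Jensen's inequality finishes the proof. ∎

One difficulty remains. In Proposition 7 the exponents $a$ and $b$ depend on the state. They cannot simply be replaced by $a_*$, because the resulting factor $L^{O(\delta)}$ is unbounded at fixed $\delta$. We use the outermost hooks to tune $(a,b)$ to prescribed values, and then average over those values.

**Proposition 9.** For integers $0\le n\le\delta_0L-1$,

$$\sum_{|Y|+|Y'|\le n}w(Y,Y')\ge\kappa\Big(\frac{n+1}L\Big)^\eta.$$

*Proof.* Proposition 7 and (5.4) give $w(\emptyset,\emptyset)\ge\kappa L^{-\eta}$. By monotonicity in $n$, it suffices to treat $n=9m$ with $m_0\le m\le\delta_1L$. Here $m_0$ is a large constant and $\delta_1$ a small one.

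Fix partitions $Y_\circ,Y_\circ'$ of size at most $m/8$, and integers $t,t'\in[m,9m/8]$. For integers $s,s'\in[m,3m]$, form $Y$ by adjoining the outer hook $(s|t)$ to $Y_\circ$. Form $Y'$ from $(s'|t')$ and $Y'_\circ$ in the same way. Then $|Y|+|Y'|\le9m$, and distinct choices give distinct pairs.

In (6.1), the cross factors involving the new hook have product at least $(1-|Y_\circ|/m)^4$. The new hook contributes $O(1)$ to $\Xi$, and its weight is of order $m^{-2}$. So Proposition 7 gives

$$w(Y,Y')\ge\kappa\,m^{-4}\,\mathcal V_a(Y_\circ)\,\mathcal V_b(Y'_\circ).\tag{6.3}$$

Regard $(a,b)$ as a function of $(s,s')$, and put

$$J(s,s')=LA^{-1}(a-a_*,\,b-a_*)-(m,m).$$

By (5.4), for suitable $m_0$ and $\delta_1$,

$$|J(s,s')-(s,s')|_\infty\le m/4+C(1+m^2/L)\le m/2.$$

Extend $J$ to the square $[m,3m]^2$ by affine interpolation on lattice triangles. The last bound persists, and $J$ is $C$-Lipschitz by Lemma 5.

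For $\zeta\in[3m/2,5m/2]^2$, the map $x\mapsto\zeta+x-J(x)$ sends $[m,3m]^2$ into itself. By Brouwer's theorem, $\zeta$ is a value of $J$. Consequently, every point of the parallelogram

$$\mathcal P=(a_*,a_*)+L^{-1}A\,[5m/2,7m/2]^2$$

lies within $C/L$ of $(a,b)$ for some integer pair $(s,s')$. The parallelogram has area of order $m^2/L^2$, and it does not depend on $Y_\circ,Y'_\circ,t,t'$.

Changing $a$ by $O(1/L)$ changes $\mathcal V_a(Y_\circ)$ by a bounded factor, because $Y_\circ$ has $O(L)$ boxes. Hence (6.3) implies

$$\sum_{s,s'}w(Y,Y')\ge\kappa\,m^{-4}L^2\iint_{\mathcal P}\mathcal V_{\tilde a}(Y_\circ)\,\mathcal V_{\tilde b}(Y'_\circ)\,d\tilde a\,d\tilde b.$$

There are of order $m^2$ choices of $(t,t')$. Sum over these, and over $Y_\circ$ and $Y'_\circ$ using Lemma 8. The total is at least

$$\kappa\min_{(\tilde a,\tilde b)\in\mathcal P}(m/L)^{\tilde a^2+\tilde b^2}.$$

On $\mathcal P$ we have $\tilde a^2+\tilde b^2=\eta+O(m/L)$, and $(m/L)^{O(m/L)}\asymp1$. ∎

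**Proof of parts 2 and 3.** Let $1\le r\le L/2$. States with $|Y|+|Y'|\le L/(2\pi r)$ have momentum at most $1/r$ in absolute value. So (5.1) and Proposition 9 give the first inequality in

$$\kappa r^{-\eta}\le\frac1L\sum_{|k|\le1/r}\hat\gamma(k)\le\frac Cr\int_0^r\gamma(x)\,dx\le Cr^{-\eta}.$$

The second follows from $\gamma\ge0$, $\hat\gamma\ge0$ and Fejér's identity

$$\frac1r\int_{-r}^r\Big(1-\frac{|x|}r\Big)\gamma(x)\,dx=\frac1L\sum_k\hat\gamma(k)\Big(\frac{\sin(kr/2)}{kr/2}\Big)^2.$$

The third follows from part 1, since $\eta<1$.

Part 1 also shows that, for a small constant $\epsilon$, the interval $[0,\epsilon r]$ carries at most half of $\int_0^r\gamma$. On $[\epsilon r,r]$ we have $\gamma\le C\epsilon^{-\eta}r^{-\eta}$. Hence $\gamma\ge\kappa r^{-\eta}$ on a subset of $[\epsilon r,r]$ of measure at least $\kappa r$. This proves part 2.

Part 3 is the case $r=L/2$, since $N_0=2\int_0^{L/2}\gamma$. ∎
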